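# Sieving and Sweeping: Tight Bounds for Counting Triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor in the exponent, the time needed to count the triangulations of $n$ points in the plane. We give an algorithm with running time $2^{O(\sqrt{n\log n})}$, which improves the $n^{O(\sqrt n)}$ bound of Marx and Miltzow [SoCG 2016]. We also prove that, under the randomized Exponential-Time Hypothesis, no algorithm runs in time $2^{o(\sqrt{n\log n})}$. The lower bound concerns plain point sets in general position, without holes, weights or forbidden edges. It holds even for counting modulo a fixed prime.

## 1 Introduction

Let $S$ be a set of $n$ points in the plane, no three of them on a line. A triangulation of $S$ is a maximal non-crossing set of segments spanned by $S$, and $\mathrm{tr}(S)$ denotes the number of triangulations. For points in convex position this is a Catalan number. For arbitrary point sets, all known algorithms took exponential time until Marx and Miltzow [17] achieved $n^{O(\sqrt n)}=2^{O(\sqrt n\log n)}$. A recent paper of Rote [18] still lists this as the best bound.

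Many planar problems can be solved in time $2^{O(\sqrt n)}$ and, under standard hypotheses, no faster. It is natural to expect the same of counting triangulations. We show that the true complexity lies strictly between this expectation and the known bound.

**Theorem 1 (Algorithm).** *Given a set $S$ of $n$ points in general position, $\mathrm{tr}(S)$ can be computed in time $2^{O(\sqrt{n\log n})}$.*

**Theorem 2 (Lower Bound).** *Assume the randomized Exponential-Time Hypothesis. Then no algorithm computes $\mathrm{tr}(S)$ for sets of $n$ points in general position in time $2^{o(\sqrt{n\log n})}$. The same holds for computing $\mathrm{tr}(S)$ modulo $p$, for every sufficiently large fixed prime $p$.*

The main obstacle to a lower bound is that a point set has no walls. Every segment occurs in some triangulation, so every gadget can interact with every other. For a tight bound we must prevent this exactly, and we can afford only a constant number of points per gadget on average.

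### 1.1 Preliminaries

Points have rational coordinates, and running times omit factors polynomial in their bit length. A triangle is *empty* if its interior contains no point of the set. We often use that a segment crossed by no edge of a triangulation belongs to it. Directed edges are added formally, with opposite edges cancelling. We write $\partial\Delta$ for the counterclockwise boundary of a triangle $\Delta$.

**Lemma 3 (Tiling).** *Consider a multiset of triangles spanned by $S$ whose boundaries sum to the counterclockwise boundary of the convex hull. If the triangles are all empty, or if every point of $S$ is a vertex of one of them, then they form a triangulation.*

*Proof.* By additivity of winding numbers, almost every point of the hull is covered exactly once. In particular, no vertex of one triangle lies inside another. So in both cases the triangles are empty and tile the hull. ∎

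The *randomized Exponential-Time Hypothesis* (rETH) says that, for some $\gamma>0$, no bounded-error algorithm solves 3SAT on $N$ variables in time $O(2^{\gamma N})$. We use three published results.

- **Isolation [7].** If, for every $\gamma>0$, 3SAT on formulas with at most one satisfying assignment can be solved in randomized time $O(2^{\gamma N})$, then rETH fails.
- **Sparsification [11].** For every $\gamma>0$ there is a $\kappa$ such that, in time $2^{\gamma N}N^{O(1)}$, a 3-CNF can be written as a disjunction of at most $2^{\gamma N}$ 3-CNFs on the same variables, in each of which every variable occurs at most $\kappa$ times.
- **Plane graphs [1].** A set of $k$ points spans $2^{O(k)}$ plane straight-line graphs.

### 1.2 Results

Theorem 2 rests on a deterministic reduction.

**Theorem 4 (Reduction).** *There is a constant $p_0$ such that the following holds for every fixed prime $p\ge p_0$ and every fixed $\kappa$. Let $\varphi$ be a 3-CNF with $N$ variables, each occurring at most $\kappa$ times. In polynomial time one can construct a set $S$ of $O(N^2/\log N)$ points in general position such that*

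- *$p$ divides $\mathrm{tr}(S)$ if $\varphi$ is unsatisfiable, and*
- *$p$ does not divide $\mathrm{tr}(S)$ if $\varphi$ has exactly one satisfying assignment.*

The algorithm solves a more general problem, which also covers polygons with holes and forbidden edges.

**Theorem 5 (Allowed Triangles).** *Let $S$ be a set of $n$ points in general position whose convex hull is a triangle. Given a list of allowed triangles, the triangulations that use only allowed triangles can be counted in time $2^{O(\sqrt{n\log n})}$.*

Sections 2–4 prove the lower bound. Sections 5 and 6 give the algorithm and can be read independently.

### 1.3 The Key Ideas

**Sieves.** We replace a point $v$ by a tiny convex arc, a *cup*, with $(p-1)/2$ edges. Modulo $p$, this cancels all triangulations in which $v$ has between $2$ and $(p-1)/2$ neighbors on the side that the cup faces. We then put a second point so close to $v$ that only a few prescribed segments pass between the two. In a surviving triangulation, either one of these segments is present or $v$ has many neighbors. We call this gadget a *sieve*.

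The danger is that cups supply each other with neighbors. We therefore place all sieves on a single convex arc, facing outwards, and bend the computation into a zigzag that crosses this arc again and again. A counting argument then excludes the second alternative.

**Shifts.** If two rows of points are arithmetic progressions, many segments pass through the same sieve. A row of sieves can thus force a bundle of parallel edges whose common shift is free. The shift carries $\Theta(\log N)$ bits across the bundle, while each edge carries one bit along it. Hence $N/\log N$ rows of length $N$ suffice to evaluate a formula.

**Pieces.** A separator with $\sqrt n$ vertices seems to need $\sqrt n\log n$ bits. We sweep the triangulation and cut it canonically into $O(n/\log n)$ connected pieces, such that any path inside a piece can be described by $O(\log n)$ bits. Separators that visit $O(\sqrt{n/\log n})$ pieces then need only $O(\sqrt{n\log n})$ bits.

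### 1.4 Related Work

| year | contribution | idea | cite |
|---|---|---|---|
| 1980 | cubic time for simple polygons | guess the triangle on an edge | [12] |
| 1993, 2012 | $n^{O(k)}$ for $k$ onion layers | paths to the hull | [4, 2] |
| 2013 | $O(2^nn^2)$ | sweep with monotone paths | [3] |
| 2016 | $n^{O(\sqrt n)}$ | canonical layers and paths | [17] |
| 2019 | #P-completeness for polygons with holes | crossing corridors | [9] |

In 1977, Lloyd [16] showed that it is NP-hard to decide whether a given set of segments contains a triangulation. Alvarez, Bringmann, Curticapean and Ray [2] proved this problem W[2]-hard in the number of onion layers. Eppstein [9] proved that counting the triangulations of a polygon with holes is #P-complete. All three reductions rely on an input that forbids edges. We know of no published running-time lower bound for plain point sets.

On the algorithmic side, Lingas [14] and Knauer and Spillner [13] used separators to find minimum weight triangulations in time $n^{O(\sqrt n)}$. Marx and Miltzow [17] made separators canonical by combining small breadth-first layers with paths to the outside. We use their idea on the level of pieces, together with fundamental cycles as in Lipton and Tarjan [15] and the recursion of Klincsek [12]. Our bound on the number of pieces resembles the amortization in persistent search trees [20].

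Counting triangulations along a nearly flat arc, as in Lemma 7, follows Hurtado and Noy [10], Bacher and Mouton [5], and Rutschmann and Wettstein [19]. Dittmer and Pak [8] used gadgets that vanish modulo a prime to show that counting linear extensions of two-dimensional posets is hard. Packing logarithmically many variables into one choice also appears in the lower bounds of Bodlaender, Nederlof and van der Zanden [6].

## 2 Cups

We first derive the lower bound from the reduction.

*Proof of Theorem 2 by Theorem 4.* Let a 3-CNF with at most one satisfying assignment be given, and fix $\gamma>0$. Sparsify it. Each resulting formula again has at most one satisfying assignment. Theorem 4 turns it into a point set with $n\log n=O(N^2)$. An algorithm as in Theorem 2 would decide each formula in time $2^{o(N)}$, after repetitions to reduce the error if it is randomized. The total time is $O(2^{2\gamma N})$. As $\gamma$ is arbitrary, rETH fails by isolation. ∎

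**Definition 6 (Cup).** Let $v$ be an interior point of a set $X$ in general position, and let $\ell$ be a non-vertical line through $v$ that misses all other points. A *cup of length $m$* at $v$ is a set $K=\{x_0,\dots,x_m\}$, listed from left to right on the graph of a strictly convex function, such that for all distinct $y,z\in X\setminus\{v\}$ and all $i<j$:

- **(K1)** the triangles $x_iyz$ and $vyz$ have the same orientation, and so do all $x_jyz$;
- **(K2)** the triangle $x_ix_jy$ is counterclockwise if and only if $y$ is above $\ell$.

If $d$ is a rightward direction vector of $\ell$, the points $v+\theta i\,d+(0,\theta^2i^2)$ form a cup for all small $\theta>0$. Put
$$U_m(a)=\binom{2m+a-1}{m}-\binom{2m+a-1}{m-1}.$$

**Lemma 7 (Expansion).** *Contracting $K$ to $v$ maps every triangulation of $(X\setminus\{v\})\cup K$ to a triangulation of $X$. A triangulation in which $v$ has $a$ neighbors above $\ell$ and $b$ neighbors below $\ell$ has exactly*
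$$U_m(a)\binom{m+b-1}{b-1}$$
*preimages. They all contain the path $x_0\dots x_m$ and differ only in edges incident to $K$.*

*Proof.* Replace all points of $K$ by $v$ and discard the triangles that degenerate. By (K1), the other triangles remain empty and keep their orientation. The sum of the boundaries does not change, so Lemma 3 gives a triangulation $T$.

A preimage of $T$ consists of the triangles of $T$ not incident to $v$, one triangle $x_iyz$ for every triangle $vyz$, and triangles with at least two vertices in $K$. Let $y_1,\dots,y_a$ and $z_1,\dots,z_b$ be the upper and lower neighbors of $v$, from left to right. The triangle on $y_1z_1$ has apex $x_0$, since with any other apex it would contain $x_0$. Likewise, the triangle on $y_az_b$ has apex $x_m$. By convexity, (K1) and (K2), no segment crosses the path $x_0\dots x_m$. This path divides the remaining region into an upper and a lower polygon.

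In the upper polygon, the triangles spanned by $K$ fill the cup up to a path with some number $j$ of edges. There are $[t^m](tC(t))^j$ ways to do this, where $C(t)$ is the Catalan generating function. Each of these $j$ edges, and each of the $a-1$ edges $y_iy_{i+1}$, then carries one further triangle. These triangles can be interleaved in $\binom{j+a-1}{j}$ orders. Every order is valid by (K1), (K2) and Lemma 3. Summing over $j$ and using $1/(1-tC)=C$, we obtain $[t^m]C(t)^a$, which is the ballot number $U_m(a)$.

The lower polygon contains no chord of $K$, so it contributes $\binom{m+b-1}{b-1}$. ∎

**Lemma 8 (Congruences).** *Let $2m+1$ be a power of an odd prime $p$. Then, modulo $p$,*
$$U_m(1)\equiv2(-1)^m,\qquad U_m(a)\equiv0\quad(2\le a\le m),\qquad \binom{m+b-1}{b-1}\equiv\prod_{j=1}^{b-1}\frac{2j-1}{2j}\quad(b\le p).$$

*Proof.* Let $P=2m+1$. The first claim follows from $\binom{P-1}{i}\equiv(-1)^i$. For the second, we have $(1+t)^{2m+a-1}\equiv(1+t^P)(1+t)^{a-2}$, which has no term of degree $m-1$ or $m$. The third follows from $m\equiv-1/2$. ∎

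## 3 Sieve Systems

We now translate $\varphi$ into a combinatorial problem. Section 4 realizes this problem by points. Hidden constants may depend on $\kappa$ and $p$, unless we call them absolute.

**Columns and groups.** Let $Q$ be the largest power of two not exceeding $\sqrt N$, where we assume $N\ge4$. Color the clauses with $3\kappa$ colors so that clauses sharing a variable get different colors. Form a sequence of $M=O(N)$ *columns*. It starts with $2Q$ *blanks*, one *marker*, and $2Q$ further blanks. Then come the clauses, sorted by color, with $2Q$ blanks between consecutive colors.

Two variables *clash* if they occur in distinct clauses at most $2Q$ columns apart. Each variable clashes with $O(Q)$ others. Color the variables greedily, and cut the color classes into groups $X_1,\dots,X_g$ of size at most $\log_2Q$. Then $g=O(N/\log N)$.

A column is *active in stage $t$* if it is a clause containing a variable of $X_t$. Any two columns active in the same stage are more than $2Q$ apart. Put $Q_t=2^{|X_t|}\le Q$, and identify the assignments of $X_t$ with the numbers $0,\dots,Q_t-1$.

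**Rows.** There are rows $R_0,\dots,R_{2g+2}$. Each element has an *entry position* $\lambda$ and an *exit position* $\rho$. The first and the last row consist of the single element $(\lambda,\rho)=(0,0)$. The odd rows are called *short*, and the rows $R_{2t}$ with $1\le t\le g$ are called *long*.

These rows are made of cells. Cell $i$ has one *post* and four *ports*, whose positions are $(100i,100i)$ plus the following offsets.

| | post | $I_0$ | $O_1$ | $I_1$ | $O_0$ |
|---|---|---|---|---|---|
| short | $(0,0)$ | $(10,\,20.25)$ | $(20.25,\,10)$ | $(30,\,40.25)$ | $(40.25,\,30)$ |
| long | $(0,0)$ | $(10,\,5.25)$ | $(5.25,\,10)$ | $(30,\,25.25)$ | $(25.25,\,30)$ |

A short row has cells $1,\dots,M$, one per column. It also has a *left anchor* at $\lambda=\rho=-45$ and a *right anchor* at $\lambda=\rho=100M+155$.

The long row $R_{2t}$ has cells $1,\dots,M+2Q_t-2$. It also has *pegs* at $\lambda=\rho=100j+45$ and $\lambda=\rho=100j+85$, for $0\le j\le M+2Q_t-2$.

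We make the following changes.

1. In every short row, delete $I_0$ from the cell of the marker.
2. If column $i$ is active in stage $t$, move $O_0$ in cell $i$ of $R_{2t-1}$ to offset $(40.25,29)$.
3. For each such $i$ and each $0\le\sigma<Q_t$, add a port $I_*$ to cell $i+2\sigma$ of $R_{2t}$. If $\sigma$ does not satisfy the clause, its offset is $(11,6.25)$. If $\sigma$ satisfies the clause, its offset is $(11,20.25)$, and $O_0$ in that cell is moved to offset $(10.25,30)$.

As active columns are far apart, no cell is changed twice. Within a row, all entry positions are distinct, and so are all exit positions.

**Sieves.** *Layer $r$* lies between $R_r$ and $R_{r+1}$. It contains *sieves*, each with an integer *value*.

- Layers $2t-1$ and $2t$ form stage $t$. Each has the values $200k$ and $200k+40$, for $0\le k\le M+Q_t$.
- The values in layer $0$ are the entry positions in $R_1$ of the anchors, the posts, the port $I_1$ of the marker, and the ports $I_0$ of all other columns.
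- The values in layer $2g+1$ are the exit positions in $R_{2g+1}$ of the anchors, the posts, the ports $O_0$ of the blanks, and the ports $O_1$ of all other columns.

Consecutive values in a layer differ by at most $160$.

**Definition 9 (Walls and Solutions).** A *wall* of a sieve with value $h$ in layer $r$ is a pair $(y,z)\in R_r\times R_{r+1}$ with $\rho(y)+\lambda(z)=h$. There are two kinds of *conflict*.

- Walls $(y,z)$ and $(y',z')$ in the same layer conflict if $\rho(y)<\rho(y')$ and $\lambda(z)>\lambda(z')$.
- For odd $r$, a wall ending in $z\in R_r$ and a wall starting in $y\in R_r$ conflict if $\lambda(z)<\lambda(y)$ and $\rho(y)<\rho(z)$. For even $r$, both inequalities are reversed.

A *solution* chooses one wall for every sieve so that no two chosen walls conflict.

**Lemma 10 (Solutions).** *The solutions are in bijection with the satisfying assignments of $\varphi$. In every solution, both layers of a stage use the same posts and pegs of its long row. These include the first and the last peg, and consecutive ones are at most $160$ apart.*

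*Proof.* **One layer.** Consider a layer of stage $t$. Only integer positions can sum to an integer. Modulo $100$, the relevant integer positions are among $0,10,29,30,55$ in the short row and $0,10,11,30,45,85$ in the long row. Therefore:

- a wall of value $200k$ joins two posts, or an anchor and a peg;
- a wall of value $200k+40$ joins $O_1$ to $I_1$, an unchanged exit position of $O_0$ to $I_0$, an active $O_0$ to $I_*$, or an anchor and a peg.

List the chosen walls by value. They are free of conflicts exactly if the positions of both ends never decrease. So the position in the short row grows by at most $40$ and at most $160$, in alternation. The first wall must use the left anchor and the first peg. The last wall must use the right anchor and the last peg.

It follows that the short end stays at the left anchor up to some value $200\sigma+40$. It then visits the post of cell $1$, a port of cell $1$, the post of cell $2$, and so on up to a port of cell $M$. Finally it stays at the right anchor. Here $0\le\sigma<Q_t$, and column $i$ is joined to cell $i+2\sigma$ of the long row. We call $\sigma$ the *shift*. Conversely, each such shift gives non-decreasing positions at both ends.

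**One row.** Conflicts of the second kind occur only between ports of the same cell. From the offsets we read off that $I_0$ conflicts with $O_1$ but not with $O_0$, and that $I_1$ conflicts with $O_0$ but not with $O_1$. The port $I_*$ behaves like $I_1$ if the corresponding $\sigma$ satisfies the clause, and like $I_0$ otherwise. In particular, in every short row each column has a *bit* $\beta$ and uses the ports $I_\beta$ and $O_\beta$.

**One stage.** In $R_1$ the marker has bit $1$ and all other columns have bit $0$. Suppose that all blanks have bit $0$ in $R_{2t-1}$, and let $\sigma,\sigma'$ be the shifts of the two layers of stage $t$. Let $\mu$ be the marker column. Its cell in $R_{2t+1}$ is reached from cell $\mu+2\sigma'$ of the long row. That cell is entered by column $\mu+2(\sigma'-\sigma)$.

If $\sigma'\ne\sigma$, this column is a blank. The marker would then have to use $I_0$, which we deleted. Hence $\sigma'=\sigma$. The bit of a column therefore changes exactly when it is $0$ and $\sigma$ satisfies the clause of that column. This also keeps the blanks at $0$ for the next stage.

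Thus the shifts determine all walls, and the last layer causes no conflict exactly if every clause has been satisfied. ∎

## 4 From Sieves to Points

### 4.1 The Point Set

**Rows.** Row $R_r$ is placed near the point
$$c_r=\bigl(2^r,\;(-1)^{r+1}(1-\eta4^r)\bigr).$$
So the short rows lie above the $x$-axis and the others below it. For small $\eta>0$, the points $c_r$ are in strictly convex position. The segment $c_rc_{r+1}$ meets the axis in a point $(o_r,0)$ that lies on no other segment $c_ic_j$. This holds for $\eta=0$, because the sums $2^i+2^j$ are distinct, and hence for small $\eta$.

If the ends of $c_rc_{r+1}$ are displaced by $\varepsilon y$ and $\varepsilon z$, its crossing with the axis moves by
$$\pm\,\varepsilon\bigl(\rho_r(y)+\lambda_{r+1}(z)\bigr)+O(\varepsilon^2).$$
Here $\rho_r$ and $\lambda_{r+1}$ are linear forms that vanish on the direction of the segment. We choose the sign, depending on $r$, so that both forms are positive on the upward direction.

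For $1\le r\le2g+1$, the forms $\lambda_r,\rho_r$ are coordinates on the plane. Put $\varepsilon=\delta^2$ for a small $\delta$. Place the element $(\lambda,\rho)$ of $R_r$ at $c_r+\varepsilon y$, where $\lambda_r(y)=\lambda$ and $\rho_r(y)=\rho$. The first and the last row are placed at $c_0$ and $c_{2g+2}$. Walls are now segments.

**Sieves.** For a sieve with value $h$ in layer $r$, let $x=o_r\pm\delta^2h$, with the sign of that layer. Add three points $u,v,w$ with abscissae $x-\delta^3$, $x+\delta^3$ and $x+2\delta^3$, on the parabola that has height $-\delta^6x^2$ at abscissa $x$. Call the resulting set $S_0$. For small $\delta$ it has the following properties.

**(S1)** *The segments that cross $uv$ are exactly the walls of this sieve.*

Indeed, its walls meet the axis within $O(\delta^4)$ of $x$. All other segments between row points stay at distance $\Omega(\delta^2)$. A segment from a row point to a sieve point meets the path through all sieve points only at its end. Finally, the sieve points are in convex position.

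**(S2)** *Two walls cross if and only if they conflict.*

Walls of the same layer cross exactly if their ends are in opposite orders. Walls of different layers can meet only near a common row. Magnify a short row by $1/\varepsilon$ and let $\delta\to0$. In the $(\lambda,\rho)$-plane, an arriving wall becomes a ray pointing down, and a departing wall becomes a ray pointing left. In a long row, the rays point up and right. This gives the second kind of conflict.

We perturb $S_0$ slightly into general position, which preserves these properties.

**Cups.** Each point $v$ is an interior point of $S_0$. Let $\ell_v$ be the line $uv$, turned slightly counterclockwise about $v$. The points above $\ell_v$ are exactly $u$ and the points of the short rows.

Let $H=O(N)$ be the largest size of a short row. The first and the last sieve of each layer are called *heavy*. For a heavy sieve, let $m_v$ be the smallest integer $m\ge6H+3$ such that $2m+1$ is a power of $p$. For all other sieves, let $m_v=(p-1)/2$.

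The set $S$ is obtained by replacing every $v$ with a cup of length $m_v$ along $\ell_v$, using a common small $\theta$. Each cup then satisfies Definition 6 whether or not the others are contracted.

Every layer contributes $O(N)$ points, so $|S|=O(N^2/\log N)$. Each of our constantly many small parameters only has to give the right sign to polynomially many polynomials of bounded degree. Values of the form $2^{-N^{O(1)}}$ suffice, so the construction takes polynomial time.

### 4.2 Only Solutions Survive

Let $T$ be a triangulation of $S$. A sieve is *open* if $T$ contains none of its walls. Let $a(v)$ be the number of points above $\ell_v$ that are adjacent to its cup. The sieve is *starved* if it is open and $a(v)\le m_v$.

**Lemma 11 (Cancellation).** *The number of triangulations of $S$ with a starved sieve is divisible by $p$.*

*Proof.* Fix a sieve, and consider the triangulations in which it is the leftmost starved one. Group them by the result of contracting its cup to $v$.

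Within a group, only edges incident to this cup vary, and $a(v)$ is constant. The cup lies below the lines of all other cups. So the set of starved sieves is the same for all preimages, and each group is a full set of preimages.

In the contracted triangulation, $uv$ is an edge by (S1). The interior point $v$ also has a neighbor strictly above the line $uv$, and this neighbor lies in a short row. Thus $2\le a(v)\le m_v$. By Lemmas 7 and 8, the size of the group is divisible by $p$. ∎

**Lemma 12 (Starvation).** *If $p$ exceeds an absolute constant, then every triangulation with an open sieve has a starved sieve.*

*Proof.* Suppose that the cups of $k$ open sieves have altogether $U$ neighbors in the short rows. Contracting the cups gives a planar bipartite graph, which has at most $2(k+U)$ edges. Allowing for the neighbor $u$, one of these sieves satisfies
$$a(v)\le3+2U/k.\tag{1}$$

Assume first that some heavy sieve is open. Among the heavy sieves, ordered along the axis, take a maximal run of $k$ open ones. On each side, the next heavy sieve, if there is one, has a wall in $T$. An edge from the run to a short row that lies beyond the short row of this wall would cross the wall. The run and its two neighbors occupy at most $k+2$ consecutive layers. Hence $U\le(k+2)H\le3kH$, and (1) gives $a(v)\le6H+3\le m_v$.

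Now assume that no heavy sieve is open. Take a maximal run of $k$ open sieves. It lies between two walls of the same layer whose values differ by at most $160(k+1)$. These walls do not conflict, so the positions of their short ends differ by at most the same amount.

An edge from the run to a short row crosses neither wall. It therefore ends in the short row of this layer, at a position between those two. Thus $U=O(k)$ with an absolute constant. For large $p$, (1) gives $a(v)\le(p-1)/2$. ∎

### 4.3 Solutions Do Not Cancel

**Lemma 13 (Rooms).** *Let $\mathcal W$ be a solution. There is a set of segments, containing $\mathcal W$, that belongs to every triangulation of $S_0$ containing $\mathcal W$ and has the following properties. It cuts the convex hull into faces, each with at most $C_0$ points in its closure, where $C_0$ is an absolute constant. No point $v$ is an end of one of these segments.*

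*Proof.* We take the walls, the hull edges, and one path along each short row.

Call a post, anchor or peg a *joint* if a wall of $\mathcal W$ ends in it. By Lemma 10, every joint has walls in both adjacent layers, and the first and last points of every short or long row are joints. The outermost walls therefore form two paths that enclose all row points. Since the $c_r$ are in convex position, each face outside these paths is bounded by hull edges and at most two walls. It contains points of at most two sieves.

Let $y,y'$ be consecutive joints of a short row, and consider the region between their walls. No segment passes near the row without ending in it, again by convex position. An edge entering the region near the row cannot cross the walls at $y$ and $y'$. So it either joins two of the at most six row points there or, in the magnified picture, it is a downward or leftward ray from one of them.

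If $y$ is the left anchor, there are no points in between, and $yy'$ is uncrossed. Otherwise a cell lies between $y$ and $y'$. Suppose its bit is $0$, so there is a downward wall at $I_0$ and a leftward wall at $O_0$. We claim that the path $y,I_0,O_0,y'$ is uncrossed.

- The path increases in both coordinates, so no ray from one of its vertices crosses it.
- Each of $yO_0$, $I_0y'$ and $yy'$ crosses one of the two walls.
- Without crossing a wall, $O_1$ can be joined only to $I_0$, to $O_0$, or downwards.
- Without crossing a wall, $I_1$ can be joined only to $O_0$, to $y'$, or leftwards.

None of the edges in the last two items crosses the path, which proves the claim. For bit $1$, the same check with the two coordinates exchanged shows that $y,O_1,I_1,y'$ is uncrossed. Moving $O_0$ to offset $(40.25,29)$ affects neither check.

These paths separate the stages from each other and from the first and last layers. Each remaining face lies between the walls of two consecutive joints of a long row, or between two consecutive walls of the first or last layer. By Lemma 10, it contains a bounded number of points. ∎

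**Lemma 14 (Weight of a Solution).** *If $p$ exceeds an absolute constant, then the number of triangulations of $S$ containing a given solution $\mathcal W$ is not divisible by $p$.*

*Proof.* Any segment between two different points $v$ crosses a wall of $\mathcal W$. So no two cups are adjacent, and expanding one cup does not change the neighbors of another. Applying Lemma 7 to one cup at a time, the number in question equals
$$\sum_T\ \prod_v U_{m_v}(a_v)\binom{m_v+b_v-1}{b_v-1}.$$
Here $T$ ranges over the triangulations of $S_0$ that contain $\mathcal W$, and $a_v,b_v$ count the neighbors of $v$ above and below $\ell_v$.

This sum factors over the faces of Lemma 13, and $a_v,b_v\le C_0$. Let $p>2C_0$. By Lemma 8, all terms with some $a_v\ge2$ vanish modulo $p$. Up to a unit, the factor of a face is therefore congruent to
$$\sum\ \prod_v\ \prod_{j=1}^{b_v-1}\frac{2j-1}{2j},\tag{2}$$
where the sum is over those triangulations of the face in which all its points $v$ have $a_v=1$.

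This sum is not empty. For each sieve, let $yz$ be its wall, and add the segments $yv$, $zv$, $vw$, $yw$ and $zw$. They run alongside that wall, and they cross neither a wall nor each other. The triangle $yzw$ contains only the point $v$. In any triangulation extending these segments, every $v$ has exactly the neighbors $y,z,w$, and so $a_v=1$.

Hence (2) is a positive rational number. It belongs to a finite set that depends only on $C_0$. It suffices to take $p$ larger than all numerators and denominators in this set. ∎

*Proof of Theorem 4.* By Lemmas 11 and 12, $\mathrm{tr}(S)$ is congruent modulo $p$ to the number of triangulations without an open sieve. Two walls of the same sieve conflict. So by (S2), each such triangulation contains exactly one solution. Lemmas 10 and 14 complete the proof. ∎

## 5 Canonical Pieces

We turn to the algorithm.

*Proof of Theorem 1 by Theorem 5.* Add three points whose triangle encloses $S$, and fix a triangulation of the added region. Allow its triangles and all empty triangles of $S$. ∎

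From now on the hull of $S$ is a triangle, whose vertices we call *outer*. After a shear, all abscissae are distinct. We order the points from left to right and denote the last one by $r$. Put $s=\lceil\log_2n\rceil$.

**Definition 15 (Light Sets).** For each $t\in S$, fix a vertical line $V_t$ slightly to the right of $t$. A *mark* is an intersection of some $V_t$ with a segment spanned by $S$. A *shadow* is the set of points of $S$ lying vertically below a segment between two marks. A set is *light* if it is contained in a set of at most $s$ points that is the symmetric difference of at most seven shadows.

Subsets of light sets are light. There are $n^{O(1)}2^s=n^{O(1)}$ light sets, and they can be listed in polynomial time.

**Definition 16 (Canonical Partition).** Let $T$ be a triangulation, and partition $S$ into *pieces*. The last point of a piece is its *center*, and $c(v)$ denotes the center of the piece containing $v$. The components of a piece after deleting its center are its *branches*. The partition is *canonical* if:

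- **(P1)** every piece induces a connected subgraph of $T$;
- **(P2)** every edge $uv$ with $c(u)<c(v)$ satisfies $c(u)<v$;
- **(P3)** every branch is light;
- **(P4)** no piece is light, except possibly the one containing $r$.

**Lemma 17.** *Every triangulation has exactly one canonical partition.*

*Proof.* Insert the points from left to right. After inserting $v$, consider its component among the inserted points that are still unassigned. If this component is not light, or if $v=r$, make it a piece.

No component is left over, since its last point would have a neighbor further right, which would have joined it. Properties (P1) and (P4) are clear. A branch was left unassigned when its last point was inserted, so it is light. If an edge $uv$ violated (P2), then $v$ would have been assigned together with $u$.

Conversely, take any canonical partition. Suppose that, before inserting $v$, the sweep has produced exactly its pieces with center less than $v$. By (P2), no edge joins two inserted unassigned points of different pieces. So the component of $v$ lies in the piece of $v$. If $v$ is not a center, the component lies in a branch and is light. If $v$ is a center, the component is the whole piece, and the sweep outputs it by (P4). ∎

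**Lemma 18 (Few Pieces).** *The canonical partition has at most $2n/s+6$ pieces.*

*Proof.* Let $k$ be the number of pieces. Call a triangle *mixed* if it meets three pieces, and let $k'$ be the number of mixed triangles. Contract the pieces and join each mixed triangle to its three pieces. This gives a simple bipartite planar graph, so $3k'\le2(k+k')$ and $k'\le2k$.

Let $P$ be a piece without an outer point. For each edge $uv$ leaving $P$, put $t=\min\{c(u),c(v)\}$. By (P2), the edge crosses $V_t$, and we choose this mark on it. Every triangle has zero or two edges leaving $P$. In the second case, we join their marks by a segment.

These segments form disjoint closed curves, which cross exactly the edges leaving $P$. Hence $P$ is the set of points enclosed an odd number of times. Shooting vertical rays upwards shows that $P$ is the symmetric difference of the shadows of the non-vertical segments.

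A segment is vertical if its two marks use the same $t$. This happens in every triangle that is not mixed. In a mixed triangle, it happens for the piece with the smallest center. So, over all pieces, there are at most $2k'\le4k$ non-vertical segments.

By (P4), every piece contains an outer point, or has more than $s$ points, or has at least eight non-vertical segments. Thus $k\le3+n/s+k/2$. ∎

Next we define a spanning tree whose fundamental cycles meet few pieces. Put $D=\lceil\sqrt{2n/s+6}\,\rceil$. The *depth* $d(v)$ is the distance from the piece of $v$ to the piece of $r$, in the graph obtained by contracting all pieces. Let $k_i$ be the number of pieces whose depth is congruent to $i$ modulo $D$. Let $i^*$ be the smallest index that minimizes $k_i$. Then $k_{i^*}\le D$.

Given a residue $i$, the *key* of an edge $uv$ is

- $0$, if $c(u)=c(v)$;
- $1$, if $c(u)\ne c(v)$ and $d(u)=d(v)\equiv i\pmod D$;
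- $2+d(u)+d(v)$, otherwise.

Ties are broken by a fixed order on pairs of points.

**Lemma 19 (Short Cycles).** *Let $\Theta$ be the minimum spanning tree of $T$ for the keys with $i=i^*$. For every edge $uv$ outside $\Theta$, the tree path from $u$ to $v$ meets at most $3D+2$ pieces, each in a single subpath.*

*Proof.* Call a depth *special* if it is congruent to $i^*$. The *blocks* of a special depth are the components induced by the points of that depth. The blocks of any other depth are its pieces.

Kruskal's algorithm first spans every piece and then every block. By induction on $j\ge1$, it then joins every block of depth $j$ by exactly one edge to the tree already formed on the smaller depths. So each such block has a parent block of depth $j-1$.

Assume $d(u)\le d(v)$. Let $j$ be the largest special depth that is at most $d(u)$, or $j=0$ if there is none. Let $A$ and $A'$ be the ancestor blocks of $u$ and $v$ at depth $j$. We claim that $A=A'$.

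This is clear for $j=0$. For $j>0$, let $E$ be the set of edges between $A$ and depth $j-1$. Every triangle has zero or two edges in $E$. Hence every closed walk uses $E$ an even number of times. Suppose that $A\ne A'$. Walk from $A$ to $A'$ through $uv$, staying at depths at least $j$. Return through the parent edge of $A'$, the depths below $j$, and the parent edge of $A$. This walk uses $E$ exactly once, a contradiction.

The tree path thus stays within the depths $j,\dots,j+D$ and meets at most two blocks of each depth. The blocks of special depth contain at most $D$ pieces in total, and all other blocks are single pieces. Finally, $\Theta$ induces a subtree on each piece. ∎

## 6 Counting Labelled Triangulations

To count each triangulation once, the dynamic program must verify that it uses the canonical partition and the true depths. We attach labels to the points that make this possible.

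**Definition 20 (Labels).** A *label* of a point $v$ is a tuple $(c,d,W,f,G)$ of the following form.

- $c\ge v$ is a point, and $d\in\{0,\dots,n\}$, with $d=0$ exactly if $c=r$.
- If $c\ne r$, then $W$ is a set with last point $c$ that is not light, but becomes light when its first point is removed. If $v\ge\min W$, we require $v\in W$. If $c=r$, then $W$ is empty.
- If $c\ne r$, then $f$ is an ordered pair of points. Otherwise it is undefined.
- If $v\ne c$, then $G$ is a connected plane graph on $B\cup\{c\}$, where $B$ is light, $v\in B$, $c\notin B$, and $G-c$ is connected. Otherwise it is undefined.

There are $n^{O(1)}$ labels, because $s+1$ points span only $2^{O(s)}$ plane graphs. The labels can be listed in polynomial time by backtracking.

The *intended* label of $v$ consists of its center, its depth, and three further entries. The set $W$ is the shortest suffix of its piece that is not light. The pair $f$ is the lexicographically first directed edge from the piece to a point of smaller depth. The graph $G$ is induced by the branch of $v$ together with the center.

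A labelling of $T$ is *valid* if it satisfies three local conditions and three counting conditions. The local conditions apply to every edge $(v,u)$, in both directions.

- **(L1)** If $c(u)=c(v)$, then $u$ and $v$ agree in $d,W,f$. If moreover $v\ne c(v)$, then $vu$ is an edge of $G(v)$. If neither point equals $c(v)$, then $G(u)=G(v)$.
- **(L2)** If $c(u)<c(v)$, then $c(u)<v$.
- **(L3)** $|d(u)-d(v)|\le1$. If $d(u)=d(v)-1$, then $(v,u)$ is not lexicographically smaller than $f(v)$.

In the counting conditions, $(v,u)$ ranges over the directed edges of $T$.

- **(C1)** $\sum_{v\ne c(v)}\deg_{G(v)}(v)=\#\{(v,u):v\ne c(v),\ c(u)=c(v)\}$.
- **(C2)** $\sum_{v=c(v)}|W(v)|=\#\{v:v\in W(v)\}$.
- **(C3)** $\#\{v:v=c(v)\ne r\}=\#\{(v,u):f(v)=(v,u),\ d(u)=d(v)-1\}$.

**Lemma 21.** *The intended labelling is the only valid labelling of $T$.*

*Proof.* The intended labelling is valid by construction. Consider any valid labelling, and group the points by their value of $c$.

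Let $v\ne c(v)$. By (L1), every neighbor of $v$ in its group is a neighbor in $G(v)$. By (C1), there are no other neighbors in $G(v)$. Following the edges of $G(v)$, we see that all points of $B$ have the same $c$ and $G$, and that $c$ belongs to the group. So the group is connected, $c$ is its last point, $B$ is a branch, and $G(v)$ is the induced graph on $B\cup\{c\}$. This gives (P1) and (P3), and (L2) is (P2). By (L1), the entries $d,W,f$ are constant on each group.

By (C2), every set $W$ is contained in its group. By Definition 20, it is then the shortest suffix of the group that is not light. This gives (P4), so the partition is canonical.

Each piece contributes at most one to the right side of (C3). Hence, for every piece except that of $r$, the pair $f$ is an edge to a point whose value of $d$ is smaller by one. Together with (L3), this shows that $d$ is the depth and that $f$ is the first such edge. ∎

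*Proof of Theorem 5.* We describe the algorithm, prove it correct, and bound its running time.

**The algorithm.** We run the following procedure for every residue $i$ modulo $D$. Keys are computed from the labels and $i$. From now on, points carry labels, and two opposite edges cancel only if their labels agree. A *tile* is an allowed empty triangle with labelled vertices whose edges satisfy (L1)–(L3).

A *fragment* is either a single labelled point, or a path in $G-c$ all of whose points carry the same label $(c,d,W,f,G)$. There are $n^{O(1)}$ fragments. A *state* is a pair $(e,C)$, where $e$ is a directed edge and one of the following holds:

- $C=0$; or
- $C$ is a counterclockwise simple polygon that is the concatenation of at most $9D+6$ fragments and has $e$ as its edge of largest key.

We keep a vector $\tau$ of counters. It records both sides of (C1)–(C3) and the numbers $k_0,\dots,k_{D-1}$ of centers in each residue class. Each counter is at most $n^2$ and is a sum of contributions from points and edges. We charge each inner point to the triangle directly above it, and each inner edge to the triangle directly below it. The outer points and edges are charged to the outer face. Let $\tau(\Delta)$ be the charge of a tile $\Delta$.

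Set $F(e,0,\tau)=1$ if $\tau=0$, and $F(e,0,\tau)=0$ otherwise. For $C\ne0$, set
$$F(e,C,\tau)=\sum F(e_1,C_1,\tau_1)\,F(e_2,C_2,\tau_2).$$
The sum is over all tiles $\Delta$, states $(e_1,C_1)$ and $(e_2,C_2)$, and vectors $\tau_1,\tau_2$ such that
$$\partial\Delta=e-e_1-e_2,\qquad C=\partial\Delta+C_1+C_2,\qquad\tau=\tau(\Delta)+\tau_1+\tau_2.$$
The enclosed area decreases in each step, so the recursion is well founded.

Finally, for every labelling of the outer triangle with counterclockwise edges $e_1,e_2,e_3$, add up the products $\prod_jF(e_j,C_j,\tau_j)$ with $C_1+C_2+C_3=e_1+e_2+e_3$. Keep only the terms whose total counters, including the outer charge, satisfy (C1)–(C3) and have $i$ as the smallest index minimizing $k_i$. The output is the sum over all $i$.

**Correctness.** Unfolding the recursion expresses the output as a number of trees of tiles, rooted at the outer face. In each tree, the boundaries of the tiles sum to the outer boundary. By Lemma 3, the tiles form a triangulation $T$.

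The two occurrences of each inner edge must cancel, so they carry the same labels. Therefore every point has the same label in all its tiles. The labelling is valid. By Lemma 21 it is the intended one, and $i=i^*$.

The tree of tiles is a spanning tree of the dual graph of $T$. The edges that it does not cross thus form a spanning tree of $T$. For each state $(e,C)$ with $C\ne0$ in the tree, $C$ bounds the tiles of the corresponding subtree, so it is the fundamental cycle of $e$. As $e$ has the largest key on $C$, the spanning tree is the minimum spanning tree $\Theta$. The whole tree of tiles is therefore determined by $T$.

Conversely, take a triangulation by allowed triangles, with its intended labelling and $i=i^*$. A path inside a piece consists of at most three fragments: a path in a branch, the center, and another path in a branch. By Lemma 19, every fundamental cycle of $\Theta$ gives a state. So the dual tree of $\Theta$ occurs in the sum, and every triangulation is counted exactly once.

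**Running time.** There are $n^{O(D)}$ states, counter vectors and terms in the recursion. A tree of tiles has $O(n)$ nodes, so all numbers have polynomially many bits. Since $D=O(\sqrt{n/\log n})$, the total time is $n^{O(D)}=2^{O(\sqrt{n\log n})}$. ∎

**Remark (On the hypothesis).** The lower bound uses randomness only to isolate a satisfying assignment. Isolation is needed because the nonzero weights of different solutions could cancel modulo $p$. We do not know whether Theorem 2 follows from the deterministic ETH.

**Remark (On the geometry).** The points of Theorem 4 have coordinates with polynomially many bits, and the construction uses several very different scales. We leave open whether the lower bound holds for integer coordinates of polynomial magnitude.
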